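\documentclass[a4paper,11pt]{amsart}
\usepackage{hyperref,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Local billiard characterization of ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study invariant hypersurfaces in the phase space of convex billiards in $\R^d$, $d\geq3$. For an ellipsoid, the lines tangent to a confocal caustic form such a hypersurface. Our main result is that, if the axes are distinct, this hypersurface survives no small analytic perturbation of the table, unless the new table is again an ellipsoid. Nothing is assumed about the dynamics on the perturbed hypersurface, and it need not come from a caustic. Thus in higher dimensions one invariant hypersurface is enough for a local version of the Birkhoff conjecture.
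\end{abstract}

\maketitle

\section{\bf Introduction and main result}

Let $S\subset\R^d$ be a smooth closed hypersurface with positive principal curvatures. Its billiard map $\mathcal B_S$ acts on the oriented lines crossing $S$. We call a hypersurface $\Sigma$ in the space of lines \emph{invariant} if $\mathcal B_S(\Sigma)=\Sigma$. The basic example is given by the ellipsoid
$$
E=\Big\{\sum_{i=1}^d \frac{x_i^2}{a_i}=1\Big\},\qquad 0<a_1<\dots<a_d .
$$
For every $\mu\in(0,a_1)$, the set $\Sigma_\mu$ of lines tangent to the confocal ellipsoid $\sum x_i^2/(a_i-\mu)=1$ is invariant.

In the plane invariant curves are abundant, by the string construction and by Lazutkin's theorem \cite{L}. For $d\ge3$ two special kinds of invariant hypersurfaces are understood. If $\Sigma$ consists of the tangent lines of a convex caustic, then $S$ is an ellipsoid, by Berger \cite{Ber} and Gruber \cite{Gr}. If $\Sigma$ consists of the lines meeting $S$ at a fixed angle $\delta\in(0,\pi/2)$, then $S$ is a sphere, by Bialy \cite{B0,B1}. In both cases the form of $\Sigma$ is prescribed in advance. The problem of understanding general invariant hypersurfaces was raised in \cite{B0,B1}, and again in \cite{BB}.

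We prove a rigidity theorem in which the form of $\Sigma$ is not prescribed. Let $M\subset\R^N$ be a compact analytic submanifold. We say that $M'$ is \emph{$(\rho,\varepsilon)$-close} to $M$ if $M'=(\mathrm{id}+w)(M)$, where $w$ is real analytic and extends holomorphically, with $|w|<\varepsilon$, to the $\rho$-neighborhood of $M$ in $\C^N$. The space of lines is embedded in $\R^{2d}$ as $T\mathbf S^{d-1}$.

\begin{theorem}\label{main}
Let $E\subset\R^d$, $d\geq3$, be an ellipsoid with distinct axes, and let $0<\mu<a_1$. For every $\rho>0$ there exists $\varepsilon>0$ with the following property. If $S$ is $(\rho,\varepsilon)$-close to $E$, and $\mathcal B_S$ has an invariant hypersurface $\Sigma$ which is $(\rho,\varepsilon)$-close to $\Sigma_\mu$, then $S$ is an ellipsoid.
\end{theorem}

For $d=2$ the statement is false, by the string construction. One cannot conclude that $\Sigma$ comes from a caustic: already for $S=E$, every function of the $d-1$ integrals has invariant level sets. The proof uses only the part of $\Sigma$ near one Liouville torus. In particular, an analytic table near $E$ with just one analytic first integral, close to the caustic parameter near such a torus, is an ellipsoid. Our result is local and analytic. We make no claim about ellipsoids with equal axes, or about hypersurfaces far from the $\Sigma_\mu$.

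The closest results in the plane are the local theorems on the Birkhoff conjecture by Avila, De Simoi and Kaloshin \cite{ADK}, Kaloshin and Sorrentino \cite{KS}, and Huang \cite{H}. They require infinitely many caustics. A proof of the planar conjecture for a foliated neighborhood of the boundary has recently appeared in \cite{O}. In higher dimensions, splitting of separatrices for perturbed ellipsoids was studied in \cite{DFR}. Clarke and Turaev \cite{CT} proved that the boundary is unstable for \emph{generic} analytic tables whose geodesic flow has a transverse homoclinic orbit. That generic perturbations of an integrable system destroy invariant hypersurfaces is an idea of Poincar\'e and Fermi, see \cite{BFGG}. Theorem \ref{main} determines all the exceptions in a full neighborhood of $(E,\Sigma_\mu)$.

As in \cite{ADK,KS}, we compare $S$ with the ellipsoid which approximates it best. The linearized condition says that a derivative of the perturbation has telescoping sums along orbits. Each term of such a sum depends on one impact point only. Following Abel's elimination method from web geometry (see \cite{PP}), we recover the middle term from the sum by a differential operator. Long sums then force the perturbation to continue meromorphically to a Jacobian, where its poles can be found.

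In Section 2 we recall the billiard in an ellipsoid. Section 3 contains the lemmas, Section 4 solves the linearized problem, and in Section 5 we prove Theorem \ref{main}.

\section{\bf Preliminaries and previous results}

The material of Sections 2.1 and 2.2 is classical, see \cite{MV,DR,Mu}. We put $n=d-1\ge2$.

\subsection{Billiard in an ellipsoid}
Let $u_0<a_1<u_1<\dots<u_n<a_{n+1}$ be the elliptic coordinates, so that $E=\{u_0=0\}$. A line touches $n$ confocal quadrics. We only use lines for which the parameters $\lambda=(\lambda_0,\dots,\lambda_{n-1})$ of these quadrics satisfy
$$
0<\lambda_0<a_1<\lambda_1<a_2<\dots<\lambda_{n-1}<a_n .
$$
Fix one such value $\lambda^*$ with $\lambda_0^*=\mu$. Consider the curve of genus $n$
$$
y^2=A(s)\Lambda(s),\qquad A(s)=\prod_{i=1}^{n+1}(a_i-s),\quad \Lambda(s)=\prod_{j=0}^{n-1}(\lambda_j-s).
$$
By Jacobi's separation of variables, the momenta along a line are $y_i/2A(u_i)$, where $P_i=(u_i,y_i)$ lies on the curve. For $i\geq1$ we have $u_i\in[a_i,\lambda_i]$, with the convention $\lambda_n=a_{n+1}$. The sums
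$$
\sum_{i=0}^n\int^{P_i}\frac{\Lambda(s)\,ds}{4(\lambda_j-s)y}
$$
are constant along the line and are canonically conjugate to the $\lambda_j$.

Let $\alpha=\mathbf r(s)\,ds/y$ be the vector of holomorphic differentials whose period over the oval above $[a_i,\lambda_i]$ is $\pi$ times the $i$-th basis vector. The components of $\mathbf r$ form a basis of the polynomials of degree less than $n$. Let $L$ be the period lattice. Taking $P_1,\dots,P_n$ at the point $x$ where the line leaves $E$, put
\begin{equation}\label{abel}
\ph=\sum_{i=1}^n\int_{a_i}^{P_i}\alpha .
\end{equation}
To keep track of the signs of the $x_i$, we regard $\ph$ as a point of $\T^n=\R^n/2\pi\Z^n$. Then $(\ph,\lambda)$ are analytic coordinates near a Liouville torus, and $\mathcal B_E$ takes the form
$$
T(\ph,\lambda)=(\ph+\omega(\lambda),\lambda),\qquad \omega=\int_{P_-}^{P_+}\alpha .
$$
Here $P_\pm$ are the two points above $s=0$, suitably ordered, and the path runs above $[0,\lambda_0]$ through the branch point $\lambda_0$. The Hamiltonian fields of the $\lambda_j$ are constant on each torus. That of $\lambda_0$ is a nonzero multiple of $\mathbf r(\lambda_0)\cdot\partial_\ph$.

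Write $U(s)=\prod_{i=1}^n(s-u_i)$, $z_i=x_i/\sqrt{a_i}$ and $\hat x_i=x_i/a_i$. Thus $z$ lies on the unit sphere, and $\hat x$ is normal to $E$. If $v$ is the unit vector of the line, then
\begin{equation}\label{xz}
z_i^2=\frac{U(a_i)}{\prod_{l\ne i}(a_i-a_l)},\qquad
|\hat x|^2=\frac{(-1)^nU(0)}{A(0)},\qquad
\langle\hat x,v\rangle^2=\frac{\Lambda(0)}{A(0)} .
\end{equation}
We denote by $K=z(\T^n\times\{\lambda^*\})$ the projection of the chosen torus. It is a connected compact subset of the sphere with nonempty interior.

\subsection{Complexification}
Outside a set of codimension two, a point $\ph\in\C^n$ determines by (\ref{abel}) a unique divisor $D(\ph)=P_1+\dots+P_n$. This correspondence is locally biholomorphic there, in particular near real $\ph$. The coefficients of $U$ are meromorphic in $(\ph,\lambda,a)$ and $L$-periodic.

For a point $P$ of the curve, let $\Theta_P\subset\C^n$ be the closure of $\{\ph:P\in D(\ph)\}$. This hypersurface is $L$-invariant. It is irreducible, being the image of the $(n-1)$-st power of the universal cover of the curve. Put $\Theta_\pm=\Theta_{P_\pm}$. Then $T\Theta_-=\Theta_+$, and the divisor of $U(0)$ is $\Theta_++\Theta_--2\Theta_\infty$.

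For a finite branch point $e$, the function $\sqrt{U(e)}$ is meromorphic on $\C^n$, with divisor $\Theta_e-\Theta_\infty$. For a set $B$ of finite branch points different from $\lambda_1$, put
$$
w_B=\prod_{e\in B}\sqrt{U(e)} .
$$
These $2^{2n}$ functions transform under $L$ by the $2^{2n}$ distinct characters of $L/2L$.

\subsection{A one-parameter family of tori}
Let $t=\lambda_1$ vary in a small complex disc $\Delta$ around $t_*=\lambda_1^*$, the other $\lambda_j=\lambda_j^*$ being fixed. For real $t$ these tori lie in $\Sigma_\mu$. This is where we need $d\ge3$. On $\C^n\times\Delta$ consider the fields
$$
X=\tfrac12\,\mathbf r(t)\cdot\partial_\ph,\qquad Y=\chi(t)\,\mathbf r(\lambda_0)\cdot\partial_\ph ,
$$
where $\chi$ is any nonvanishing holomorphic function. Let $V$ be the derivative in $t$ at fixed $u$. So $Vh=0$ means that, locally, $h$ depends only on the impact point.

Let $\Omega=\big(\frac1{s-t}+p(s)\big)\frac{ds}y$, with $\deg p<n$, be the differential with zero periods over the $n$ ovals. Its only pole is the branch point $t$. Comparing principal parts and periods gives Rauch's formula $\partial_t\alpha=\frac12\mathbf r(t)\,\Omega$. Hence
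\begin{equation}\label{V}
V=\partial_t+\zeta X,\quad \zeta=\sum_i\int_{a_i}^{P_i}\Omega;\qquad
\omega'\cdot\partial_\ph=\kappa X,\quad \kappa=\int_{P_-}^{P_+}\Omega .
\end{equation}
For $m\in\Z$ define $V_m$ by $V_m(h\circ T^m)=(Vh)\circ T^m$. Then
\begin{equation}\label{Vm}
V_m=V+c_mX,\qquad c_m=\zeta\circ T^m-\zeta-m\kappa .
\end{equation}
The fields $X,Y$ are preserved by $T$.

The field $V$ has a pole only along $\Theta_t$, which we call the \emph{fold}. Near its generic point, $w=\sqrt{t-u_1}$ and $u_1,\dots,u_n$ are local coordinates, and $2wV=\partial_w$. Thus the direction of $V$ is transversal to the fold.

By Lagrange interpolation, the field $\mathbf r(s_0)\cdot\partial_\ph$ has components
$$
\dot u_i=y_i\prod_{l\neq i}\frac{s_0-u_l}{u_i-u_l}.
$$
At fixed $u$ we have $y_i=\mathrm{const}\cdot\sqrt{t-u_i}$. This gives the following property.

\smallskip
(I) \emph{If the $u_i$ are fixed, distinct, and different from the branch points, then $Xu_1,\dots,Xu_n$ are linearly independent functions of $t$. The same holds for $Yu_1,\dots,Yu_n$.}

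\section{\bf Some lemmas}

Below, $Z$ denotes an irreducible piece of a complex hypersurface in $\C^n\times\Delta$, not contained in a fiber $t=\mathrm{const}$. Statements about $Z$ refer to its generic points. We often use the following remark, which is clear in flow-box coordinates.

\smallskip
(II) \emph{Let $h$ be holomorphic, possibly multivalued, off $Z$. Let $W$ be a holomorphic field transversal to $Z$. If $Wh$ extends holomorphically across $Z$, then so does $h$.}

\begin{lemma}\label{focus}
Suppose that $V$ is tangent to $Z$.

1. The fields $X$ and $Y$ are transversal to $Z$.

2. If $V_m$, $m\ne0$, is also tangent to $Z$, then either $m=1$ and $Z\subset\Theta_-$, or $m=-1$ and $Z\subset\Theta_+$.
\end{lemma}

\begin{proof}
1. If on $Z$ the $u_i$ are distinct and are not branch points, then $Z$ is given by an equation in $u$ alone, and (I) applies. Divisors containing a conjugate pair give a set of codimension two, and $Z$ is not in the fold. So in the remaining cases $Z$ lies in $\Theta_e$ for a fixed branch point $e$ (possibly $\infty$), or in $\{P_1=P_2\}$. In a fiber, $Z$ is then parametrized by $n-1$ free points of the curve. Its conormal is the differential $p(s)ds/y$, $\deg p<n$, vanishing at these points. Generically $p(t)\neq0$ and $p(\lambda_0)\ne0$, which is the claim.

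2. Replacing $Z$ by $T^mZ$ and $m$ by $-m$ if needed, assume $m>0$. By part 1 and (\ref{Vm}), we have $c_m=0$ and $V=V_m$ on $Z$. So along an orbit of $V$ in $Z$, the $s$-coordinates of both $D=D(\ph)$ and $D'=D(\ph+m\omega)$ are constant. Along this orbit, $c_m$ is the integral of $\Omega$ over a chain with boundary $D'-D-m(P_+-P_-)$.

Continue this function of $t$ analytically towards $t=0$, avoiding the fixed branch points and the nonzero $s$-coordinates of $D,D'$. Near $s=t=0$ we have $\Omega=-2\,d(1/y)+p_1\,ds/y$ with $p_1$ holomorphic. Therefore
$$
c_m=-2\,\frac{(n'_+-n'_-)-(n_+-n_-)-2m}{y(P_+)}+O(1),\qquad t\to0,
$$
where $n_\pm,n'_\pm$ are the multiplicities of $P_\pm$ in $D,D'$. Since $y(P_+)\to0$, the numerator vanishes. As $Z$ has codimension one, each of $D,D'$ has at most one point above $s=0$. Hence $m=1$ and $n_-=n'_+=1$.
\end{proof}

In particular $c_m\not\equiv0$ for $m\neq0$. The same computation gives $\kappa=-4/y(P_+)+O(1)$, so $\kappa\not\equiv0$. It follows that
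\begin{equation}\label{twist}
k\cdot\omega'(t)\not\equiv0\qquad\text{for all }k\in\R^n\setminus\{0\}.
\end{equation}
Indeed, otherwise $k\cdot\mathbf r(t)\equiv0$, and $k\cdot\alpha$ does not depend on $t$. But the rational function $(k\cdot\alpha/ds)^2$ has odd order at the moving point $s=t$.

\begin{lemma}\label{theta}
The function $c_1$ vanishes on $\Theta_-$ to order exactly two. On $\Theta_-$ one has $(U(0)\circ T)/U(0)=-1$ and $w_B\circ T=\pm w_B$, with the minus sign exactly when $\lambda_0\in B$.
\end{lemma}

\begin{proof}
For $\ph\in\Theta_-$, we pass from $\ph$ to $\ph+\omega$ by moving $P_1$ from $P_-$ through $\lambda_0$ to $P_+$, the other points being fixed. Among the roots $\sqrt{U(e)}$, only $\sqrt{U(\lambda_0)}$ changes sign.

For $\ph$ near $\Theta_-$, let $D(\ph+\omega)=\sum P_i'$. Here $P_1$ is near $P_-$, $P_1'$ is near $P_+$, and $P_i'$ is near $P_i$ for $i\geq2$. Put
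$$
\ell(p)=\Big(\int_{P_+}^{P_1'}-\int_{P_-}^{P_1}+\sum_{i\ge2}\int_{P_i}^{P_i'}\Big)\frac{p(s)\,ds}{y}.
$$
Then $\ell$ kills polynomials of degree less than $n$, and $c_1=\ell(1/(s-t))$. To first order, the Vandermonde determinant gives $u_1'=-u_1+O(u_1^2)$ and $u_i'=u_i+O(u_1^2)$ for $i\geq 2$. This proves the claim about $U(0)$, and shows that
$$
\ell(p)=u_1^2\Big(\frac{p'(0)}{y(P_+)}+b_1p(0)+\sum_{i\ge2}b_i\,p(u_i)\Big)+O(u_1^3)
$$
with $b_i$ independent of $p$ and $u_1$. The bracket kills polynomials of degree less than $n$. So it is a nonzero multiple of the divided difference with nodes $0,0,u_2,\dots,u_n$. On $1/(s-t)$ this divided difference equals $-t^{-2}\prod_{i\geq2}(t-u_i)^{-1}\ne0$.
\end{proof}

\begin{lemma}\label{fold}
Let $Vh=0$.

1. Suppose $h$ continues analytically along all paths in $(\C^n\times\Delta)\setminus(\Theta_+\cup\Theta_-)$. Then every branch of $h$ near a generic point of $\Theta_+$ coincides, as a function of $u$, with a branch near $\Theta_-$.

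2. If $h$ is meromorphic on $\C^n\times\Delta$, then it is $2L$-periodic, and $h=\sum_BR_Bw_B$ with $R_B$ rational functions of the coefficients of $U$.
\end{lemma}

\begin{proof}
Near a generic point $\ph_*$ of the fold, $h$ does not depend on $w$. So it is unchanged when $P_1$ is replaced by its conjugate:
\begin{equation}\label{even}
h(\ph_*+v)=h(\ph_*-v),\qquad v=\int_t^{P_1}\alpha .
\end{equation}
This identity persists under continuation in $P_1$. A path from $t$ to a point near $P_+$ gives part 1.

In part 2, (\ref{even}) holds for all paths, and also at $\ph_*+l$ for every $l\in L$. Hence
$$
h(\ph_*+v+l)=h(\ph_*-v-l)=h(\ph_*+v-l).
$$
So $h$ is $2L$-periodic. Decomposing by characters gives $h=\sum R_Bw_B$, where each $R_B$ is a rational function on the Jacobian and $VR_B=0$. By (\ref{even}), $R_B$ is unchanged when any $P_i$ is conjugated. Therefore it is a symmetric rational function of $u$, and it does not depend on $t$.
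\end{proof}

\begin{lemma}\label{relation}
Let $h_m$ be finitely many germs with $V_mh_m=0$ and $Y(\sum h_m)=0$. Suppose they continue along all paths in the complement of an analytic hypersurface of $\C^n\times\Delta$ containing no fiber. Then all $h_m$ are constant.
\end{lemma}

\begin{proof}
Suppose not. Discard the constant terms and shift the indices so that the largest one is $0$. Let $Z\ne\Theta_+$ be a component of the hypersurface. If $V$ is transversal to $Z$, then every branch of $h_0$ extends across $Z$ by (II). Otherwise, by Lemma \ref{focus}, $Y$ and all $V_m$ with $m<0$ are transversal to $Z$. Then $\sum h_m$ and all $h_m$ with $m<0$ extend, and hence so does $h_0$.

Sets of codimension two are removable, so $h_0$ continues along all paths off $\Theta_+$. By Lemma \ref{fold} it extends across $\Theta_+$ as well. It is then holomorphic on $\C^n\times\Delta$ and $2L$-periodic. So it is constant on each fiber, and $Vh_0=0$ makes it constant. This is a contradiction.
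\end{proof}

The next lemma is the elimination step. We need it uniformly over nearby families of tori. Let $a^\nu\to a$. Replace $\lambda_0=\mu$ by $\lambda_0=G_\nu(t)$, where $G_\nu\to\mu$ uniformly on $\Delta$ and $G_\nu$ is holomorphic and real for real $t$. Define $T_\nu$ and $V_{m,\nu}$ for these families as before, $V_{0,\nu}$ being the $t$-derivative at fixed $u$. Let $Y_\nu\to Y$ be holomorphic fields which are tangent to the fibers and constant on them. Put $\mathcal X=(\C^n/2\pi\Z^n)\times\Delta$.

\begin{lemma}\label{elim}
Let $M\ge1$ and $1\le j\le n$. For large $\nu$ there are functions $q_\nu$ and differential operators $Q_\nu$ of bounded order such that
$$
q_\nu\,\partial_{\ph_j}h_0=Q_\nu\Big(\sum_{m=-M}^{M-1}Y_\nu h_m\Big)
$$
for all holomorphic germs $h_m$ with $V_{m,\nu}h_m=0$. The $q_\nu$ and the coefficients of $Q_\nu$ are holomorphic on $\mathcal X$, they converge locally uniformly, and $\lim q_\nu\not\equiv0$.
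\end{lemma}

\begin{proof}
Take the ring of locally uniformly convergent sequences of holomorphic functions on $\mathcal X$, identifying sequences which eventually agree. Invert all sequences with nonzero limit. We get a local differential ring $\mathcal R$, whose residue field $\mathcal K$ is the field of meromorphic functions on $\mathcal X$.

The sequences $V_{m,\nu}$ and $Y_\nu$ are fields with coefficients in $\mathcal R$. Indeed, on a Stein manifold a meromorphic function is a quotient of holomorphic ones, with denominator nonzero at any prescribed regular point. This applies to the coefficients of $U$ as functions of $(\ph,\lambda,a)$, and $V_{0,\nu}$ is expressed rationally through their derivatives and $G'_\nu$.

Let $\mathcal D$ be the ring of differential operators over $\mathcal R$, and let $\mathcal D_+$ be the left ideal of operators without constant term. We prove the following by induction on $p$, for any distinct fields $W_1,\dots,W_p$ from our list.

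\smallskip
(a) The diagonal map $\mathcal D_+\to\bigoplus_i\mathcal D_+/\mathcal DW_i$ is onto.

(b) The ideal $\bigcap_i\mathcal DW_i$ contains an operator whose principal symbol is a product of powers of the symbols of the $W_i$.
\smallskip

Both are clear for $p=1$. For $p>1$, let $\mathcal A$ be the $\mathcal D$-module with generators $e_i$ and relations $W_ie_i=0$, $\sum e_i=0$. As an $\mathcal R$-module, $\mathcal A=\mathcal R^{p-1}\oplus\mathcal A_+$, where $\mathcal A_+$ is the cokernel in (a).

We first show that $\mathcal A$ is finitely generated over $\mathcal R$. Since $\sum e_i=0$, it suffices to treat $\mathcal De_i$ for $W_i\neq Y$. After a shift of indices we may assume $W_i=V$. Let $Q$ be given by (b) for the other $p-1$ fields. Then $e_i$ is killed by $V$ and by all the commutators $(\operatorname{ad}V)^lQ$, $l\geq0$.

Pass to the limit, and use the coordinates $(u,t)$ at a generic point, so that $V=\partial_t$. A common zero of the principal symbols of these operators is a covector $\xi=\sum\xi_i\,du_i$ on which the symbol of $Q$ vanishes identically in $t$. Then $\xi(Y)\equiv0$ or $c_m\xi(X)\equiv0$ for some $m\neq0$. By (I), $\xi=0$. By the Nullstellensatz, the symbols generate all forms of some degree $N$ at this point, and hence over $\mathcal K$. By Nakayama's lemma they do so over $\mathcal R$. Thus $\mathcal De_i$ is generated by the derivatives of $e_i$ of order less than $N$.

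Now $\mathcal A\otimes\mathcal K$ has finite dimension, so it is an integrable linear Pfaffian system with meromorphic coefficients. By the Frobenius theorem, its dimension equals that of the space of solutions of the limit system $W_ih_i=0$, $\sum h_i=0$ at a generic point. These solutions continue along all paths off a hypersurface. By Lemma \ref{relation}, applied over a small generic disc, they are constant. So the dimension is $p-1$, and $\mathcal A_+\otimes\mathcal K=0$. Nakayama's lemma gives $\mathcal A_+=0$, which is (a).

To prove (b), let $Q$, of order $N$, be given by (b) for $W_1,\dots,W_{p-1}$. Modulo $\mathcal DW_p$, the operator $W_p^lQ$ equals $(\operatorname{ad}W_p)^lQ$, which lies in $\mathcal D_+$ and has order at most $N$. Apply (a) to the finitely many derivatives of orders $1,\dots,N$. We find $Q_l\in\bigcap_{i<p}\mathcal DW_i$ congruent to $W_p^lQ$ modulo $\mathcal DW_p$, of order bounded independently of $l$. For large $l$, the operator $W_p^lQ-Q_l$ satisfies (b).

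Finally, apply (a) to $Y$ and the $V_m$ with $-M\le m<M$. We get an operator $QY$ which lies in $\mathcal DV_m$ for $m\ne0$ and equals $\partial_{\ph_j}$ modulo $\mathcal DV_0$. It remains to clear the denominators of $Q$.
\end{proof}

Let $\Delta_\sigma=\{|t-t_*|<\sigma\}$ and $I_\sigma=\Delta_\sigma\cap\R$. A subscript $k\in\Z^n$ denotes a Fourier coefficient in $\ph$.

\begin{lemma}\label{sep}
There is $\beta\in(0,1)$ such that for every small $\sigma$ there are $\gamma,C>0$ with the following property, for all large $\nu$ and all $M\geq1$. Let $F,F^+,F^-$ be continuous on $\T^n\times\Delta_\sigma$, holomorphic in $t$, and bounded by $1$. Suppose
$$
\|F+F^+\circ T_\nu^M+F^-\circ T_\nu^{-M}\|_{C^1(\T^n\times I_\sigma)}\le\varepsilon\le1 .
$$
Then $|F_k|\le C\big(e^{-\gamma M|k|}+\varepsilon^\beta\big)$ on $\Delta_{\sigma/2}$.
\end{lemma}

\begin{proof}
Let $k\neq0$. By (\ref{twist}), the linear map taking $k$ to the Taylor polynomial of $k\cdot\omega'$ at $t_*$ of some fixed degree is injective. Hence for small $\sigma$ and large $\nu$, the function $\psi=k\cdot\omega_\nu$ satisfies
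$$
c(\sigma)|k|\le\sup_{\Delta_\sigma}|\psi'|\le C_0\sup_{I_{\sigma/2}}|\psi'|,
$$
with $C_0$ independent of $\sigma$ and $k$. By Cauchy's estimate, there is a disc $\Delta'\subset\Delta_{3\sigma/4}$ with real center and radius $c_0\sigma$ on which $|\operatorname{Re}\psi'|\ge c_1(\sigma)|k|$. Here $c_0$ depends only on $C_0$. By symmetry we may assume $\operatorname{Re}\psi'>0$.

Define $\Phi=F_k^+e^{iM\psi}$ in the upper half of $\Delta'$, and $\Phi=-F_k-F^-_ke^{-iM\psi}$ in the lower half. Then $|\Phi|\le2$, and the jump of $\Phi$ is $O(\varepsilon)$ in $C^1$. Subtract the Cauchy integral of the jump times a cut-off function. This changes $\Phi$ by $O(\varepsilon)$ and makes it holomorphic in the concentric disc of half the radius.

Put $\eta=e^{-\gamma_1M|k|}+\varepsilon$ with small $\gamma_1(\sigma)>0$. The corrected function is $O(\eta)$ on a smaller disc in the upper half. By the two-constants theorem, it is $O(\eta^{\beta_1})$ on the conjugate disc. There $F^-_ke^{-iM\psi}=O(\eta)$, so $F_k=O(\eta^{\beta_1})$. A second application gives $F_k=O(\eta^\beta)$ on $\Delta_{\sigma/2}$. The exponents $\beta_1,\beta$ depend only on $c_0$.
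\end{proof}

\section{\bf The linearized problem}

\begin{theorem}\label{linear}
Let $f$ be holomorphic on a connected neighborhood of $K$ in the complex sphere, and put $h=f(z)/U(0)$. Suppose that $g\circ T-g=Yh$, where $g$ is holomorphic near $\T^n\times\{t_*\}$. Then $f$ is a polynomial of degree at most two.
\end{theorem}

\begin{proof}
Put $h_m=h\circ T^m$ and fix a small $\sigma$. For real $\ph,t$ we have
\begin{equation}\label{tel}
\sum_{m=-M}^{M-1}Yh_m=g\circ T^M-g\circ T^{-M}.
\end{equation}
We use Lemmas \ref{elim} and \ref{sep} for constant sequences.

\smallskip
\underline{Step 1}. Applying $Q$ to (\ref{tel}) gives
$$
q\,\partial_{\ph_j}h+F^+\circ T^M+F^-\circ T^{-M}=0 .
$$
Here $F^\pm$ are obtained from $\mp g$ by the conjugates of $Q$ under $T^{\pm M}$. The coefficients of these operators are holomorphic on $\mathcal X$, so $F^\pm$ are bounded on $\T^n\times\Delta_\sigma$. By Lemma \ref{sep} with $\varepsilon=0$, the function $q\,\partial_{\ph_j}h$ is holomorphic for $|\im\ph|<\gamma M$, $t\in\Delta_{\sigma/2}$. Since $M$ is arbitrary and $Vh=0$, the form $dh$ is meromorphic on $\C^n\times\Delta_{\sigma/2}$. Its polar set contains no fiber.

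\smallskip
\underline{Step 2}. We claim that over $\Delta_{\sigma/8}$ the poles of $dh$ lie in $\Theta_+\cup\Theta_-$, and that $h+h_1$ extends across $\Theta_-$.

Let $Z$ be a polar component other than $\Theta_\pm$. By (II), $V$ is tangent to $Z$. By Lemma \ref{focus}, $Y$ and all $V_m$ with $m\ne0$ are transversal to it. Choose a generic point of $Z$. By (II), all $Yh_m$ with $m\neq0$ are holomorphic there. Take $M$ large. By Cartan's Theorem A, there is a holomorphic function $q$ on $(\C^n/2\pi\Z^n)\times\Delta_{\sigma/2}$, nonzero at this point, which clears the poles of all $Yh_m$ with $0<|m|\le M$.

Multiply (\ref{tel}) by $q$ and apply Lemma \ref{sep} on $\Delta_{\sigma/4}$, with $F=q\sum Yh_m$. For large $M$ we find that $F$ is holomorphic at the chosen point. Hence so is $Yh$, and by (II) so is $h$. This is a contradiction.

For $Z=\Theta_-$, the only tangent fields are $V_0$ and $V_1$. Both $Yh_0$ and $Yh_1$ are holomorphic near $\T^n\times\overline\Delta_\sigma$, because $\sigma$ is small. The same argument, with $q$ clearing the poles of the other terms, shows that $h+h_1$ extends.

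\smallskip
\underline{Step 3}. The function $V_1(h+h_1)=c_1Xh$ is holomorphic along $\Theta_-$. By Lemma \ref{theta}, $Xh$ has at most a double pole there. Since $X$ is transversal, $h$ has at most a simple pole and a logarithmic term. By Step 2 the same is true along $\Theta_+=T\Theta_-$.

The closed form $dh$ has a constant residue on each of the irreducible hypersurfaces $\Theta_\pm$. These two residues are opposite by Step 2 and equal by Lemma \ref{fold}. So they vanish. Thus $h$ is meromorphic, with at most simple poles along $\Theta_\pm$ and no other poles.

\smallskip
\underline{Step 4}. By Lemma \ref{fold}, $f=U(0)h=\sum R_Bw_B$. This function has only a pole of order at most two along $\Theta_\infty$. The same holds for each term, since the characters are distinct.

We claim that $R_B$ is a polynomial. Take a generic point of any hypersurface in the space of monic polynomials $U$, and a generic $t$. If the hypersurface is not of the form $U(e)=0$, the point has a preimage where $\ph\mapsto U$ is locally biholomorphic and $w_B\neq0$. (On the discriminant, take $P_1=P_2$.) So $R_B$ has no pole there. A pole along $U(e)=0$ would have order at least two on $\C^n$, while $w_B$ vanishes there to order at most one. This proves the claim.

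The order along $\Theta_\infty$ now gives $2\deg R_B+|B|\le2$. By (\ref{xz}), the terms with $B\subset\{a_1,\dots,a_{n+1}\}$ are polynomials of degree at most two in $z$. It remains to exclude the other terms.

Let $2\le j\le n-1$. Near a generic real point with $u_j=\lambda_j$, conjugating $P_j$ preserves $z$, and changes the sign of exactly those $w_B$ with $\lambda_j\in B$. Since $f$ is a function of $z$ near $K$, these terms are absent.

Finally, by Step 2 and Lemma \ref{theta}, $f\circ T=f$ on $\Theta_-$. So the sum of the terms with $\lambda_0\in B$ vanishes on $\Theta_-$. As $\Theta_-$ is $L$-invariant, each of these terms vanishes there. Their coefficients $R_B$ are constants, and hence they are zero.
\end{proof}

\section{\bf Proof of Theorem \ref{main}}

Suppose the theorem is false. Then there are non-ellipsoids $S_\nu\to E$ with invariant hypersurfaces $\Sigma^\nu\to\Sigma_\mu$, the convergence being uniform on fixed complex neighborhoods. We shall produce a solution of the linearized problem which contradicts Theorem \ref{linear}. Constants $C$ do not depend on $\nu$, and $\nu$ is always large.

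\smallskip
\underline{Step 1. Choice of the ellipsoid}. For $(H,b)$ near $(\operatorname{diag}\sqrt{a_i},0)$, with $H$ symmetric, write
$$
S_\nu=\{b+(1+f_\nu(z))Hz:\ |z|=1\}.
$$
For the limit surface $E$, the variation of $f$ with respect to $(H,b)$ is $-\langle H^{-1}(\dot Hz+\dot b),z\rangle$. This is an isomorphism onto the space $\mathcal P$ of polynomials of degree at most two on the sphere. By the implicit function theorem, we can choose $(H,b)$ so that $f_\nu$ is orthogonal to $\mathcal P$ in $L^2(K)$.

Apply a rigid motion tending to the identity, after which $b=0$ and $H$ is diagonal. We obtain ellipsoids $E_\nu$ with parameters $a^\nu\to a$. The orthogonality now holds on rotated copies of $K$ which tend to $K$. We have $f_\nu\not\equiv0$, and $f_\nu\to0$ on a fixed complex neighborhood of the sphere.

\smallskip
\underline{Step 2. The invariance equation}. Use the coordinates $(\ph,\lambda)$ of $E_\nu$, and put $\lambda'=(\lambda_1,\dots,\lambda_{n-1})$. Near our torus, $\Sigma^\nu$ is a graph
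$$
\lambda_0=G_\nu(\lambda')+g_\nu(\ph,\lambda'),
$$
where $g_\nu$ has zero mean in $\ph$. Let $z_\nu$, $\omega_\nu$, $T_\nu$ and $h_\nu=f_\nu(z_\nu)/U(0)$ be evaluated at $\lambda_0=G_\nu(\lambda')$. Put
$$
N(r,\sigma)=\{|\im\ph|<r,\ |\lambda_j-\lambda_j^*|<\sigma\ \text{ for }1\leq j\leq n-1\}.
$$
After decreasing $\rho$, we have $G_\nu\to\mu$ and $g_\nu,h_\nu\to0$ uniformly on $N(\rho,\rho)$.

The map $\mathcal B_S$ has as a generating function the support function of $S$, evaluated at the difference of the incoming and outgoing unit vectors (see \cite{B0}). Its first variation is twice the normal displacement of $S$ times the sine of the angle of incidence. In our case this is $2f_\nu\langle\hat x,v\rangle/|\hat x|^2$. By (\ref{xz}), it equals $f_\nu/U(0)$ times a nonvanishing function of $\lambda$.

So to first order in $f_\nu$, one reflection changes the integral $\lambda_0-G_\nu(\lambda')$ by $Y_\nu h_\nu$. Here $Y_\nu$ is a multiple of the Hamiltonian field of this integral. It is constant on each torus, and it converges to a field $Y$ as in Section 2.3. On $\Sigma^\nu$ the integral equals $g_\nu$. Thus invariance gives
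\begin{equation}\label{inv}
g_\nu\circ T_\nu-g_\nu=Y_\nu h_\nu+\mathcal E_\nu .
\end{equation}
The reflection depends holomorphically on $f_\nu$. By Taylor's formula and Cauchy's estimates,
\begin{equation}\label{quad}
|\mathcal E_\nu|\le C(\sup|f_\nu|+\sup|g_\nu|)^2 .
\end{equation}
Here the suprema may be taken over fixed, arbitrarily small complex neighborhoods: of the impact point for $f_\nu$, and of the given point and its $T_\nu$-image for $g_\nu$.

\smallskip
\underline{Step 3. Choice of domains}. Put $r=\beta\rho/16$, with $\beta$ from Lemma \ref{sep}. Near $\T^n$, the map $\ph\mapsto z(\ph,\lambda^*)$ has discrete fibers, so it is open. By Rouch\'e's theorem, there is a fixed connected complex neighborhood $\mathcal U$ of $K$ with
\begin{equation}\label{cover}
\mathcal U\subset z_\nu\big(\{|\im\ph|<r,\ \lambda'=\lambda'^*\}\big).
\end{equation}
Choose $r_0<r/4$ small, and then $\sigma$ much smaller than $r_0$. We require that $z_\nu$ map $N(4r_0,4\sigma)$ into a fixed compact subset of $\mathcal U$, and that
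$$
\Big(1-\frac r\rho\Big)\frac{\log(\rho/4\sigma)}{\log(\rho/\sigma)}\ge\frac34 .
$$
Set
$$
\delta_\nu=\sup_{N(r_0,\sigma)}(|g_\nu|+|h_\nu|).
$$
Then $0<\delta_\nu\to0$. By the three-lines and three-circles theorems, $|g_\nu|+|h_\nu|\le\delta_\nu^{3/4}$ on $N(r,4\sigma)$. By (\ref{cover}), $|f_\nu|\le C\delta_\nu^{3/4}$ on $\mathcal U$. So (\ref{quad}) gives
\begin{equation}\label{err}
|\mathcal E_\nu|\le C\delta_\nu^{3/2}\qquad\text{on }N(3r_0,3\sigma).
\end{equation}

\smallskip
\underline{Step 4. Estimate of $f_\nu$}. Fix $\lambda_j=\lambda_j^*$ for $j\geq2$. Take $\gamma$ from Lemma \ref{sep} for the disc $\Delta_{\sigma/2}$, and fix $M\ge\rho/\gamma$. Sum (\ref{inv}) along real orbits of $T_\nu$, as in (\ref{tel}), and apply the operator $Q_\nu$ of Lemma \ref{elim}. Up to a constant factor, the function
$$
F=\delta_\nu^{-1}q_\nu\,\partial_{\ph_j}h_\nu
$$
then satisfies the hypothesis of Lemma \ref{sep} on $\Delta_{\sigma/2}$. By (\ref{err}) we may take $\varepsilon=C\delta_\nu^{1/2}$. Also $|h_\nu|\le1$ on $N(\rho,\rho)$. Hence on $\Delta_{\sigma/4}$ we have two bounds:
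$$
|F_k|\le C\big(e^{-\rho|k|}+\delta_\nu^{\beta/2}\big),\qquad
|F_k|\le C\delta_\nu^{-1}e^{-\rho|k|/2}.
$$
Use the first if $\delta_\nu\le e^{-\rho|k|/4}$, and the second otherwise. In both cases $|F_k|\le Ce^{-2r|k|}$. So $|F|\le C$ for $|\im\ph|<3r/2$.

Since $\lim q_\nu\not\equiv0$, we can divide by $q_\nu$ on compact subsets, using the maximum principle on small circles where the limit does not vanish. This gives $|\partial_\ph h_\nu|\le C\delta_\nu$, and hence $|h_\nu|\le C\delta_\nu$, for $|\im\ph|<r$ and $\lambda'=\lambda'^*$. By (\ref{cover}),
\begin{equation}\label{gain}
|f_\nu|\le C\delta_\nu\ \text{ on }\mathcal U,\qquad |h_\nu|\le C\delta_\nu\ \text{ on }N(4r_0,4\sigma).
\end{equation}

\smallskip
\underline{Step 5. Estimate of $g_\nu$}. By (\ref{inv}), (\ref{err}) and (\ref{gain}), on the polydisc of radius $3\sigma$ we have
$$
\big|(e^{ik\cdot\omega_\nu}-1)\,(g_\nu)_k\big|\le C\delta_\nu|k|\,e^{-3r_0|k|},\qquad k\ne0 .
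$$
Fix $\lambda_2,\dots,\lambda_{n-1}$ in this polydisc and regard $e^{ik\cdot\omega_\nu}-1$ as a function of $t$. On $\Delta_{100\sigma}$ it is bounded by $2e^{C_1\sigma|k|}$, with $C_1$ independent of $\sigma$. Its supremum on $\Delta_\sigma$ is at least $c(\sigma)>0$. Indeed, the injectivity used in the proof of Lemma \ref{sep} is an open condition, so the oscillation of $k\cdot\omega_\nu$ on $\Delta_\sigma$ is bounded below.

By the minimum modulus theorem \cite[Ch.~I]{Le}, there is a circle around $t_*$, of radius between $2\sigma$ and $3\sigma$, on which
$$
|e^{ik\cdot\omega_\nu}-1|\ge c'(\sigma)\,e^{-C_2\sigma|k|},
$$
with $C_2$ independent of $\sigma$. We may assume that $\sigma$ was chosen with $C_2\sigma<r_0/2$. The maximum principle bounds $(g_\nu)_k$ inside this circle. Since $g_\nu$ has zero mean, we get $|g_\nu|\le C\delta_\nu$ on $N(2r_0,2\sigma)$.

\smallskip
\underline{Step 6. Conclusion}. By Montel's theorem, along a subsequence $f_\nu/\delta_\nu\to f$ locally uniformly on $\mathcal U$. Likewise $g_\nu/\delta_\nu\to g$ and $h_\nu/\delta_\nu\to h=f(z)/U(0)$ on $N(2r_0,2\sigma)$. Therefore
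$$
\sup_{N(r_0,\sigma)}(|g|+|h|)=1,\qquad g\circ T-g=Yh .
$$
By Theorem \ref{linear}, $f\in\mathcal P$. By Step 1, $f$ is orthogonal to $\mathcal P$ on $K$. So $f=0$ and $h=0$. Then $g\circ T=g$, and since $g$ has zero mean, (\ref{twist}) gives $g=0$. This contradiction proves Theorem \ref{main}. \qed

\end{document}
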